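# Approximately Solving Linear Equations Is as Hard as Matrix Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bafna and Vyas showed that finding $x$ with $\|Ax-b\|\le(1-1/\mathrm{poly}(n))\|b\|$ takes time $\tilde\Omega(n^\omega)$, assuming that computing matrix rank does. We remove the rank assumption in both of their machine models.

On the real RAM we prove an unconditional $\Omega(n^\omega)$ lower bound for rank and for the decision and search versions of approximate solving. It holds for every $\varepsilon<1$, every norm, positive semidefinite inputs and randomized algorithms. The machine may use floor, roots, exp, log, and any other analytic operation on two numbers.

On the word RAM we reduce integer matrix multiplication to a single approximate solve, so the two problems have the same exponent. Finally, we show that the real-RAM assumption of Bafna and Vyas for well-conditioned systems is false unless $\omega=2$.

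## 1. Introduction

Let $\omega$ be the exponent of matrix multiplication. For $\varepsilon<1$ we study two problems.

* **$\varepsilon$-search.** Given a satisfiable system $(A,b)$, find $x$ with $\|Ax-b\|\le\varepsilon\|b\|$.
* **$\varepsilon$-decision.** Distinguish satisfiable systems from those with $\|Ax-b\|>\varepsilon\|b\|$ for all $x$.

Both problems, and matrix rank, can be solved with $n^{\omega+o(1)}$ arithmetic operations [BH74, IMH82]. A recent preprint gives $\omega\le 9/4$ [OAI26].

### Previous results

Bafna and Vyas [BV21] reduce rank to $(1-n^{-c})$-decision for every constant $c$. They deduce $\tilde\Omega(n^\omega)$ lower bounds for $(1-n^{-c})$-search, each under a hypothesis about rank:

* for general real systems in $\ell_p$ norms, that rank needs $\Omega(n^\omega)$ time on the real RAM (their Conjecture 1);
* for positive semidefinite (PSD) systems, a stronger hypothesis covering all sparsities (Conjecture 3);
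* for integer systems, a word-RAM version (Conjecture 4);
* for well-conditioned systems, a well-conditioned version.

They note that no reduction from matrix multiplication to solving a linear system was known. Recent work over finite fields also takes the hardness of linear systems and of rank as assumptions [CMS26].

Several related problems are known to have algebraic exponent $\omega$. These include computing the determinant [BS83], computing a kernel basis [BKL91], and deterministically verifying a real matrix product [Che26]. There are also lower bounds for solvers restricted to matrix–vector queries [DEM26].

The closest result is due to Andrews [And22, Theorem 3.4], building on Andrews and Forbes [AF22]. He shows that a nonzero *polynomial* vanishing on all matrices of rank less than $r$ needs at least $\underline R(r/4)/6$ multiplications, where $\underline R$ is the border rank of matrix multiplication. With the standard generic-path argument, this gives an $\Omega(n^\omega)$ bound for rank on machines restricted to $+,-,\times,\div$ and comparisons. I have not seen this consequence stated, but that special case should be credited to Andrews. The argument needs every tested quantity to be a rational function. It does not cover machines that take square roots, as the Cholesky and Householder factorizations do.

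### New results

Let $\underline R(m)$ be the least $r$ such that the form $\operatorname{tr}(XYZ)$ on real $m\times m$ matrices is a limit of real trilinear forms of tensor rank at most $r$. We use the standard inequality
$$\underline R(m)\ge m^\omega .$$
This is Bini's theorem, combined with the equivalence of topological and algebraic border rank over $\mathbb C$ and with $\omega_{\mathbb R}=\omega_{\mathbb C}$ [BCS97, Chapters 15 and 20]. Put
$$\beta(m)=\frac{\underline R(m)-m}{12}\ \ge\ \frac{m^\omega-m}{12}.$$

The *cost* of a real-RAM algorithm, defined in Section 2, counts only its nonlinear operations. It is at most the running time.

**Theorem 1 (real RAM).** Let $1\le m\le n/3$. Fix any norm on $\mathbb R^n$, any $b\neq0$, any $\varepsilon<1$ and any $\eta>0$. A randomized algorithm with analytic operations has cost at least $\beta(m)$ if it does any one of the following.

* **(a)** On $n\times n$ PSD matrices, it distinguishes rank $3m-1$ from rank $n$ with probability at least $\frac12+\eta$.
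* **(b)** On PSD matrices $A$, it solves $\varepsilon$-decision for $(A,b)$ with probability at least $\frac12+\eta$.
* **(c)** On positive definite matrices $A$, it solves $\varepsilon$-search for $(A,b)$ with probability at least $\eta$.

With $m=\lfloor n/3\rfloor$ the bound is $\Omega(n^\omega)$, and this exponent is optimal. So Conjecture 1 of [BV21] is true, and their real-RAM bounds for general systems, PSD systems and $\ell_p$ norms hold with no hypothesis and no logarithmic loss. The parameters $\varepsilon$ and $\eta$ may depend on $n$ arbitrarily.

For the word RAM, fix $c>0$ and $p\in[1,\infty]$. A *weak solver* receives a nonsingular $n\times n$ integer matrix $A$ with $O((c+1)\log n)$-bit entries and a standard basis vector $b$. With probability at least $2/3$ it returns a rational vector $x$ with $\|Ax-b\|_p\le(1-n^{-c})\|b\|_p$.

Let MM be the problem of multiplying two $n\times n$ zero–one matrices over $\mathbb Z$. A product of matrices with $O(\log n)$-bit entries reduces to $O(\log^2n)$ instances of MM.

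**Theorem 2 (word RAM).**

* **(a)** MM reduces deterministically to one call to a weak solver on a unit lower triangular matrix of order $4n+2$. The reduction takes time $\tilde O(n^2)$, plus the time to read the answer.
* **(b)** If a weak solver for positive definite matrices runs in time $\tilde O(n^a)$ with $a>2$, then MM has a randomized $\tilde O(n^a)$-time algorithm.

Conversely, exactly solving a nonsingular integer system reduces to integer matrix multiplication with polylogarithmic overhead [BLS19]. Hence **weak solving, exact solving and MM have the same exponent on the word RAM**.

Rank reduces to MM, by running [IMH82] modulo a random prime. So Theorem 2 replaces Conjecture 4 by a hypothesis that Conjecture 4 implies and that is also necessary for the conclusion. It also shows that weak solving is at least as hard as Boolean matrix multiplication and triangle detection.

**Theorem 3 (well-conditioned systems).** Let $A$ be a real $n'\times n$ matrix with $n\le n'=O(n)$, and let $\kappa\ge1$ and $0<\varepsilon<1$ be given. A deterministic real RAM using only $+,-,\times,\div$ and comparisons can do the following.

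* **(a)** If $A$ has condition number at most $\kappa$, solve $\varepsilon$-search in the $\ell_2$ norm in time $O(n^2\log^2(n\kappa/\varepsilon))$.
* **(b)** Distinguish condition number at most $\kappa$ from rank less than $n$ in time $O(n^2\log^2(n\kappa))$.

Thus, on the real RAM, both the hypothesis and the conclusion of the well-conditioned lower bound in [BV21] fail unless $\omega=2$. Theorems 1 and 3 together determine the real-RAM exponent of all four dense problems in Table 1 of [BV21].

**Scope.** The lower bounds are in terms of $\omega$, so they are superquadratic only if $\omega>2$. The hard instances are very ill-conditioned, which Theorem 3 shows is unavoidable on the real RAM when $\omega>2$. Theorem 3 relies on unit-cost arithmetic with long numbers and gives no bit-complexity speedup. I do not settle the sparse conjectures of [BV21], or the word-RAM complexity of rank and of well-conditioned systems.

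## 2. The real-RAM model

Inputs are real symmetric $n\times n$ matrices. An algorithm for general matrices restricts to these. A *tree* is a rooted tree, possibly infinite, in which the *values* available at a node are the input entries and the numbers created at its ancestors. There are four kinds of node.

* A *linear node* creates an affine combination of available values, with arbitrary real coefficients. It has one child.
* A *gate* creates $\varphi(u_1,u_2)$, where $u_1,u_2$ are available values and $\varphi$ is real-analytic on an open subset of $\mathbb R^2$. It has one child.
* A *test* branches three ways on the sign of an available value.
* A *leaf* outputs a tuple of available values.

Every input must follow a finite path on which each gate receives arguments in its domain. The *cost* is the maximum number of gates on the path of an input. Linear nodes and tests are free.

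A *randomized algorithm of cost $s$* is a family of trees $T_\rho$ of cost at most $s$, indexed by a probability space, whose output is jointly measurable in $\rho$ and the input.

A real-RAM program [PS85] with time bound $s$ gives such a family. Fix its random bits and random reals, and unroll it. Guard each partial operation by tests, and stop with a default output on an illegal operation or after $s$ steps. A product, quotient, root, exponential, logarithm or trigonometric function is one gate. A floor or a memory address is found by comparing with $0,\pm1,\pm2,\dots$, which is free.

If tests are ignored, the instructions above a node are defined on an open set of inputs, and each value is an analytic function on that set. We identify a test with the function whose sign it tests. A tree has countably many tests.

A test $h$ on the path of $A$ is *critical at $A$* if $h(A)=0$ but $h$ does not vanish identically near $A$. The *stable part* of the path is the part before the first critical test. The input $A$ is *stable* if its path has no critical test. A noncritical test has constant sign near $A$, which gives the following fact.

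> **(S)** Every input $A'$ close enough to $A$ follows the stable part of the path of $A$, with the same test outcomes, and none of those tests is critical at $A'$. In particular, the stable inputs form an open set on which the output is continuous.

## 3. Proof of Theorem 1

We show that a cheap tree is stable at certain singular matrices. It then cannot separate them from nearby positive definite matrices.

We build the input one rank at a time, each new term much smaller than the last. If the inputs keep meeting critical tests, all these tests lie on one path. A combination of their logarithms then has a third derivative that approximates matrix multiplication. This is impossible, because third derivatives along a cheap path have small tensor rank.

Lemma 4 is a variant of arguments of Strassen [Str73] and Baur and Strassen [BS83]. Passing to a leading monomial and extracting $\operatorname{tr}(XYZ)$ are ideas inspired by [AF22, And22]. No theorem from these papers is used.

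Assume throughout that
$$12s+m<\underline R(m). \tag{1}$$
Until Section 3.5, fix one tree of cost at most $s$. For a function $F$ on symmetric matrices, $\nabla F$ denotes the symmetric matrix with $DF[\Xi]=\operatorname{tr}(\nabla F\,\Xi)$.

### 3.1 Third derivatives have small rank

**Lemma 4.** Let $h_1,\dots,h_t$ be values on the path of $A$, all nonzero at $A$. Let $F=\sum_i c_i\log|h_i|$ with $c_i\in\mathbb R$. Then the trilinear form $D^3F(A)$ has tensor rank at most $12s+t$.

*Proof.* Take all derivatives at $A$. Let $\mathcal B$ consist of the bilinear forms $Du_a\otimes Du_b$, where $a,b\in\{1,2\}$ and $(u_1,u_2)$ are the arguments of a gate on the path. There are at most $4s$ of them. Let $\mathcal T$ be the linear space of trilinear forms
$$\sum_{Q\in\mathcal B}\Big(Q(\Xi_1,\Xi_2)\,\lambda_Q(\Xi_3)+Q(\Xi_1,\Xi_3)\,\lambda'_Q(\Xi_2)+Q(\Xi_2,\Xi_3)\,\lambda''_Q(\Xi_1)\Big),$$
where $\lambda_Q,\lambda'_Q,\lambda''_Q$ are arbitrary linear forms. Every member of $\mathcal T$ has rank at most $12s$.

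We claim that every value $g$ on the path has $D^2g\in\operatorname{span}\mathcal B$ and $D^3g\in\mathcal T$. This holds for input entries and is preserved by linear nodes. For a gate $g=\varphi(u_1,u_2)$, the chain rule writes $D^2g$ as a combination of the forms $D^2u_a$ and $Du_a\otimes Du_b$. It writes $D^3g$ as a combination of the forms $D^3u_a$, the three placements of $D^2u_a\otimes Du_b$, and $Du_a\otimes Du_b\otimes Du_c$. The claim follows by induction.

By the same rule, $D^3\log|h_i|$ is a member of $\mathcal T$ plus a multiple of $(Dh_i)^{\otimes3}$. Sum over $i$. ∎

### 3.2 The inputs

Put $N=n-2m\ge m$. Write an invertible $n\times n$ matrix as
$$\theta=[\,U\mid V\mid p_1\mid\dots\mid p_N\,],\qquad U,V\in\mathbb R^{n\times m}.$$
For $d_1,\dots,d_N>0$ and $0\le k\le N$, set
$$\pi_k=(\theta,d_1,\dots,d_k),\qquad A_k=A_k(\pi_k)=UU^T+VV^T+\sum_{j\le k}d_j\,p_jp_j^T .$$
The matrix $A_k$ is PSD of rank $2m+k$. In particular, $A_{m-1}$ has rank $3m-1$ and $A_N$ is positive definite.

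A statement holds *eventually* in $d_i,\dots,d_j$ if
$$\exists\delta_i>0\ \ \forall d_i\in(0,\delta_i)\ \ \cdots\ \ \exists\delta_j>0\ \ \forall d_j\in(0,\delta_j):\ \text{the statement holds}.$$
Each threshold may depend on the earlier variables. Finitely many statements that hold eventually also hold eventually together. Limits in several of the $d$'s are meant in this sense. For example, $d_j/d_i\to0$ when $j>i$.

For a test $h$, an index $k<N$ and a multi-index $\mu=(\mu_{k+1},\dots,\mu_N)$, let $c_{h,\mu}(\pi_k)$ be the coefficient of $\prod_{j>k}d_j^{\mu_j}$ in the Taylor expansion of
$$h\Big(A_k+\sum_{j>k}d_j\,p_jp_j^T\Big)$$
at $d_{k+1}=\dots=d_N=0$. It is analytic on the open set of those $\pi_k$ for which $h(A_k)$ is defined.

Call $\pi_k$ *generic* if every $c_{h,\mu}$ that is defined and zero at $\pi_k$ vanishes on a neighborhood of $\pi_k$. There are countably many such functions. On each component of its domain, each one either vanishes identically or has a null zero set. So almost every $\pi_k$ is generic.

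### 3.3 The logarithm of a critical test

**Lemma 5.** Let $k<N$, let $\pi_k$ be generic, and let $h$ be critical at $A_k$. There are $l\in\{k+1,\dots,N\}$ and a constant $C$ such that, with $\pi_k$ fixed, the following hold eventually in $d_{k+1},\dots,d_l$. We have $h(A_l)\ne0$, and with $\Gamma=(\nabla\log|h|)(A_l)$:

1. all partial derivatives of $\log|h\circ A_l|$ of orders $1,2,3$ in the entries of $\theta$ have absolute value at most $C$;
2. $\|\Gamma p_i\|_2\le C$ for $i\le k$.

Moreover:

3. the least eigenvalue of $(p_i^T\Gamma p_j)_{k<i,j\le l}$ tends to $+\infty$.

*Proof.* Write $c_\mu=c_{h,\mu}$ and $\Sigma=\{\mu:c_\mu(\pi_k)\ne0\}$. For $\pi$ in a small ball around $\pi_k$ and small $d=(d_{k+1},\dots,d_N)$, there is an absolutely convergent expansion
$$h(A_N(\pi,d))=\sum_{\mu\in\Sigma}c_\mu(\pi)\,d^\mu. \tag{2}$$
The terms with $\mu\notin\Sigma$ vanish on the whole ball, by genericity and the identity theorem. Since $h(A_k)=0$, we have $0\notin\Sigma$.

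*The set $\Sigma$ is nonempty.* For positive $d_1,\dots,d_N$, the map
$$\theta\mapsto A_N=\theta\operatorname{diag}(1,\dots,1,d_1,\dots,d_N)\,\theta^T$$
is a submersion into the symmetric matrices, so it is open. If $\Sigma$ were empty, (2) would make $h$ vanish on open sets arbitrarily close to $A_k$. Then $h$ would vanish on a ball around $A_k$, contrary to criticality.

*The set $\Sigma$ is invariant under permuting coordinates.* The number $\mu!\,c_\mu$ is the symmetric form $D^{|\mu|}h(A_k)$ evaluated on $\mu_j$ copies of $p_jp_j^T$ for each $j>k$. The matrix $A_k$ does not involve $p_{k+1},\dots,p_N$. So, with the other parameters frozen, $c_\mu$ is a polynomial in these vectors. By genericity, $\mu\in\Sigma$ exactly when this polynomial is nonzero. Permuting $\mu$ only renames its variables.

*The leading monomial.* Choose $\mu\in\Sigma$ minimizing $\mu_N$, then $\mu_{N-1}$, and so on. By the symmetry just proved, $\mu_{k+1}\ge\dots\ge\mu_N$. As $\mu\ne0$, there is $l>k$ with $\mu_j\ge1$ for $k<j\le l$ and $\mu_j=0$ for $j>l$.

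For $k\le j\le l$, let
$$H_j=\sum_\nu c_\nu(\pi)\,d_{k+1}^{\nu_{k+1}}\cdots d_j^{\nu_j},$$
summed over those $\nu\in\Sigma$ that agree with $\mu$ in all positions after $j$. Then $H_k=c_\mu$ and $H_l=h\circ A_l$. By the choice of $\mu$,
$$H_j=d_j^{\mu_j}\,(H_{j-1}+d_jR_j)\qquad(k<j\le l)$$
with $R_j$ analytic. At a point where $H_{j-1}\ne0$, for small $d_j>0$ we therefore have
$$\log|H_j|=\mu_j\log d_j+\log|H_{j-1}+d_jR_j| .$$
The last term is analytic at $d_j=0$. As $d_j\to0$, its derivatives in the earlier variables tend to those of $\log|H_{j-1}|$, and its $d_j$-derivative stays bounded.

Induct on $j$, starting from $c_\mu(\pi_k)\ne0$. We find that eventually $H_l\neq0$, that the $\theta$-derivatives of $\log|H_l|$ of orders $1,2,3$ tend to those of $\log|c_\mu|$ at $\pi_k$, and that
$$d_j\,\partial_{d_j}\log|H_l|\to\mu_j\qquad(k<j\le l). \tag{3}$$
This proves item 1.

*The gradient.* For $1\le j\le l$, the chain rule gives
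$$\nabla_{p_j}\log|H_l|=2d_j\,\Gamma p_j,\qquad \partial_{d_j}\log|H_l|=p_j^T\Gamma p_j .$$
By item 1, the vectors $d_j\Gamma p_j$ are eventually bounded. Since $d_1,\dots,d_k$ are fixed, item 2 follows after enlarging $C$.

For $k<i<j\le l$ we get
$$\sqrt{d_id_j}\;|p_i^T\Gamma p_j|\le\sqrt{d_j/d_i}\;\|d_i\Gamma p_i\|_2\,\|p_j\|_2\to0 .$$
Together with (3), this shows that $\big(\sqrt{d_id_j}\,p_i^T\Gamma p_j\big)_{k<i,j\le l}$ tends to $\operatorname{diag}(\mu_{k+1},\dots,\mu_l)\succeq I$. So eventually
$$(p_i^T\Gamma p_j)_{k<i,j\le l}\succeq\tfrac12\operatorname{diag}(1/d_{k+1},\dots,1/d_l),$$
which proves item 3. ∎

### 3.4 A cheap tree runs out of critical tests

Fix $\theta$ and a number $B>0$, to be chosen in Lemma 7. Call $\pi_k$ *good* if there is a function $F=\sum_{i=1}^tc_i\log|h_i|$ with the following properties.

* **(G0)** We have $t\le\min(k,m)$. Each $h_i$ is a test in the stable part of the path of $A_k$, and $h_i(A_k)\ne0$.
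* **(G1)** At $\pi_k$, all partial derivatives of $F\circ A_k$ of orders $1,2,3$ in the entries of $U$ and $V$ have absolute value less than $1$.
* **(G2)** $\big(p_i^T\,\nabla F(A_k)\,p_j\big)_{i,j\le k}\succ B\,I$.

The point $\pi_0$ is good, with $F=0$.

**Lemma 6.** Let $k<m$. Suppose $\pi_k$ is good and generic, and $A_k$ is not stable. Then for some $l\in\{k+1,\dots,N\}$, the point $\pi_l$ is good eventually in $d_{k+1},\dots,d_l$.

*Proof.* Let $F$ witness that $\pi_k$ is good, and let $h$ be the first critical test at $A_k$. Take $l$ from Lemma 5. Put $F'=F+c\log|h|$, where $c>0$ is a small constant chosen before $d_{k+1},\dots,d_l$.

We have $A_l\to A_k$. By (S), eventually $A_l$ follows the stable part of the path of $A_k$ and reaches $h$, where $h(A_l)\ne0$. The function $F'$ has at most $k+1\le\min(l,m)$ terms. So (G0) holds.

The derivatives of $F\circ A_l$ in $U,V$ tend to those of $F\circ A_k$. The new term contributes at most $cC$ to each. So (G1) holds eventually if $c$ is small enough.

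For (G2), split the matrix $(p_i^T\nabla F'(A_l)p_j)_{i,j\le l}-BI$ into blocks after row and column $k$. Note that $\nabla F(A_l)\to\nabla F(A_k)$.

* If $c$ is small enough, the upper left block is eventually $\succeq\sigma I$ for a fixed $\sigma>0$. This follows from (G2) for $F$ and item 2 of Lemma 5.
* The off-diagonal blocks are eventually bounded, by item 2.
* The least eigenvalue of the lower right block tends to $+\infty$, by item 3.

Hence the Schur complement of the upper left block is eventually positive definite, and so is the whole matrix. When $k=0$, only the lower right block is present. ∎

**Lemma 7.** If $B$ is large enough in terms of $\theta$, $m$ and $s$, then no $\pi_k$ with $k\ge m$ is good.

*Proof.* Suppose $F$ witnesses that $\pi_k$ is good, with $k\ge m$. Write $A=A_k=UU^T+VV^T+S$ and $W=\nabla F(A)$, and define
$$\hat F(U',V')=F(U'U'^T+V'V'^T+S).$$
For $x,z\in\mathbb R^{n\times m}$, $y\in\mathbb R^{m\times m}$ and scalars $\tau_1,\tau_2,\tau_3$, take
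$$U'=U+\tau_1x+\tau_2Vy^T,\qquad V'=V+\tau_3z-\tau_1\tau_2\,xy .$$
Write $\operatorname{sym}(M)=M+M^T$. Modulo $\tau_1^2,\tau_2^2,\tau_3^2$,
$$U'U'^T\equiv UU^T+\tau_1\operatorname{sym}(xU^T)+\tau_2\operatorname{sym}(UyV^T)+\tau_1\tau_2\operatorname{sym}(xyV^T),$$
$$V'V'^T\equiv VV^T+\tau_3\operatorname{sym}(zV^T)-\tau_1\tau_2\operatorname{sym}(xyV^T)-\tau_1\tau_2\tau_3\operatorname{sym}(xyz^T).$$
The $\tau_1\tau_2$ terms cancel in the sum. Now compute $\partial_{\tau_1}\partial_{\tau_2}\partial_{\tau_3}\hat F(U',V')$ at $\tau=0$ in two ways, once through $F$ and once through $\hat F$. This gives
$$D^3F(A)\big[\operatorname{sym}(xU^T),\operatorname{sym}(UyV^T),\operatorname{sym}(zV^T)\big]=2\operatorname{tr}(z^TWxy)+E(x,y,z), \tag{4}$$
where, with derivatives of $\hat F$ taken at $(U,V)$,
$$E(x,y,z)=D^3\hat F\big[(x,0),(Vy^T,0),(0,z)\big]-D^2\hat F\big[(0,xy),(0,z)\big].$$
By (G1), $|E(x,y,z)|\le C_1\|x\|\|y\|\|z\|$ in spectral norms, where $C_1$ depends only on $\theta$ and the dimensions.

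Let $P=[p_1\mid\dots\mid p_m]$ and $M=P^TWP$. By (G2), $M$ is invertible and $\|M^{-1}\|\le1/B$. For $X,Y,Z\in\mathbb R^{m\times m}$, substitute
$$x=\tfrac12PM^{-1}X,\qquad y=Y,\qquad z=PZ^T .$$
Then $2\operatorname{tr}(z^TWxy)=\operatorname{tr}(XYZ)$. The error $E$ becomes a trilinear form in $X,Y,Z$ of norm at most $C_1\|P\|^2/B$. By Lemma 4, the left side of (4) is a trilinear form in $X,Y,Z$ of rank at most $12s+m$.

By (1), the form $\operatorname{tr}(XYZ)$ is at a positive distance from the set of forms of rank at most $12s+m$. We have a contradiction once $C_1\|P\|^2/B$ is less than this distance. ∎

**Proposition 8.** For every $\theta$, the following implication holds eventually in $d_1,\dots,d_{m-1}$:
$$\pi_0,\dots,\pi_{m-1}\text{ are all generic}\ \Longrightarrow\ A_{m-1}\text{ is stable}. \tag{5}$$

*Proof.* Take $B$ from Lemma 7. We show by downward induction on $k\le m-1$ that if $\pi_k$ is good, then (5) holds eventually in $d_{k+1},\dots,d_{m-1}$. The case $k=0$ is the proposition.

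If $\pi_k$ is not generic, (5) is vacuous. If $A_k$ is stable, then $A_{m-1}$ is eventually stable, by (S).

Otherwise, Lemma 6 gives $l>k$ such that $\pi_l$ is eventually good. In particular some $\pi_l$ is good, so $l\le m-1$ by Lemma 7. Thus this case cannot occur for $k=m-1$. For smaller $k$, apply the induction hypothesis to each good $\pi_l$ and concatenate the quantifiers. ∎

### 3.5 Randomized algorithms

For a bounded nonnegative measurable function $f$ of $d=(d_1,\dots,d_N)$, define
$$\Lambda_jf=\limsup_{q\to\infty,\ q\in\mathbb N}\ q\int_0^{1/q}f\;\mathrm d d_j,\qquad \Lambda f=\Lambda_1\Lambda_2\cdots\Lambda_Nf .$$
The functional $\Lambda$ is monotone and fixes constants. It vanishes on functions that are eventually zero. By Fubini's theorem, it is unchanged when $f$ is modified on a null set.

If $f\in[0,1]$ also depends measurably on a random parameter, then Fubini's theorem and the reverse Fatou lemma give $\Lambda_j\mathbb Ef\le\mathbb E\Lambda_jf$. Applying this $N$ times,
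$$\Lambda\,\mathbb Ef\le\mathbb E\,\Lambda f. \tag{6}$$

Let $\Theta$ be a nonempty bounded open set of invertible matrices $\theta$ on which
$$\operatorname{dist}\big(b,\ \operatorname{span}(U,V,p_1,\dots,p_{m-1})\big)>\varepsilon\|b\| \tag{7}$$
in the given norm. To see that one exists, take a linear functional $\lambda$ of dual norm $1$ with $\lambda(b)=\|b\|$. Put the first $3m-1\le n-1$ columns of $\theta$ in $\ker\lambda$. The distance is then $\|b\|$, and it is continuous in the invertible matrix $\theta$. The span in (7) is the column space of $A_{m-1}$.

*Proof of Theorem 1.* Suppose an algorithm $(T_\rho)$ has cost $s<\beta(m)$, so that (1) holds. For $\theta\in\Theta$ we define a measurable indicator $f(\rho,\theta,d)$.

In cases (a) and (b), let $f=1$ when $T_\rho$ is correct on both $A_{m-1}$ and $A_N$. Both inputs satisfy the promise, and they have different correct answers. In case (b) this is by (7). A union bound gives $\mathbb E_\rho f\ge2\eta$.

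In case (c), let $f=1$ when the output $x(A_N)$ of $T_\rho$ satisfies $\|A_Nx(A_N)-b\|\le\varepsilon\|b\|$. Then $\mathbb E_\rho f\ge\eta$.

We claim that if $A_{m-1}$ is stable for $T_\rho$, then $f=0$ eventually in $d_m,\dots,d_N$. Indeed $A_N\to A_{m-1}$, so by (S) the output on $A_N$ tends to the output on $A_{m-1}$. This proves the claim in cases (a) and (b). In case (c), $A_Nx(A_N)$ tends to a vector in the column space of $A_{m-1}$, and (7) applies.

Now fix $\rho$. For almost every $\theta$, the points $\pi_0,\dots,\pi_{m-1}$ are generic for $T_\rho$ for almost every $d$. By Proposition 8 and the claim, $f(\rho,\theta,\cdot)$ then agrees almost everywhere with a function that is eventually zero. So $\Lambda f(\rho,\theta,\cdot)=0$ for almost every $\theta$.

Take $\theta$ uniform in $\Theta$. By (6),
$$\eta\le\Lambda\,\mathbb E_{\rho,\theta}f\le\mathbb E_{\rho,\theta}\,\Lambda f=0,$$
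a contradiction. ∎

## 4. Proof of Theorem 2

Notation in this section is independent of Section 3. We use Kronecker substitution: the rows of a product $XY$ are the base-$K$ digits of the coordinates of $XY(K^{-1},K^{-2},\dots)^T$. A chain of equations with small coefficients generates the powers of $K$. The same chain forces every weak solution to be so large that its *relative* error is exponentially small.

### 4.1 The gadget

Let $k$ be a constant, and let $X_1,\dots,X_k,Y_1,\dots,Y_k\in\{0,1\}^{n\times n}$. Set
$$q=kn,\qquad \ell=q+1,\qquad N=(3k+1)n+2,\qquad G=4kn^2,\qquad \delta=N^{-c}.$$
Let $K$ be the least power of two with $K\ge32NG/\delta$. Thus $K=O(n^{c+3})$.

A vector $x\in\mathbb R^N$ consists of scalars $v_0,\dots,v_\ell$ and vectors $w_1,\dots,w_k,w,u_1,\dots,u_k\in\mathbb R^n$. Let $L$ be the $(N-1)\times N$ integer matrix for which $Lx$ lists
$$v_{t-1}-Kv_t\quad(t=\ell,\dots,1),\qquad w_j-Y_j\,(v_{(j-1)n+1},\dots,v_{jn})^T\quad(j\le k),$$
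$$w-\sum_jw_j,\qquad u_i-X_iw\quad(i\le k).$$

The kernel of $L$ is spanned by the vector $\phi$ that has $v_t=K^{-t}$. Every coordinate of $\phi$ other than $v_0$ lies in $[0,G/K]$, so $\|\phi\|_\infty=1$. Let $C_i=X_i[Y_1\mid\dots\mid Y_k]$. The $r$th coordinate of the $u_i$-part of $\phi$ is
$$\sum_{t=1}^q(C_i)_{rt}K^{-t},\qquad\text{where } 0\le (C_i)_{rt}\le n<K. \tag{8}$$

Every $x$ satisfies
$$\|x-v_0\phi\|_\infty\le G\,\|Lx\|_\infty. \tag{9}$$
To check this, put $\zeta=\|Lx\|_\infty$. The vector $x-v_0\phi$ has $v_0$-coordinate zero and has the same image under $L$ as $x$. The four groups of rows bound its $v_t$-, $w_j$-, $w$- and $u_i$-coordinates in turn by $\zeta$, $2n\zeta$, $3kn\zeta$ and $4kn^2\zeta$.

Call $x$ *decodable* if $v_0\ne0$ and $\|x/v_0-\phi\|_\infty\le K^{-q}/4$. Given such an $x$, compute each coordinate of $K^qu_i/v_0$ to within $1/8$ and round it to the nearest integer. By (8), the base-$K$ digits of the results are the entries of all $k^2$ products $X_iY_j$. Each of the $kn$ divisions needs only the $O(q\log K)$ leading bits of its operands. So decoding takes time $\tilde O(n^2)$ once $x$ has been read.

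Below, $b$ is always a standard basis vector. For every $p$, the weak solver's guarantee therefore implies
$$\|Ax-b\|_\infty\le1-\delta. \tag{10}$$

### 4.2 Part (a)

Take $k=1$, so that $N=4n+2$. Let $(A,b)$ be the system $v_\ell=1$, $Lx=0$. With the unknowns ordered $v_\ell,\dots,v_0,w_1,w,u_1$, the matrix $A$ is unit lower triangular and $b$ is the first basis vector.

By (10), $v_\ell\ge\delta$ and $\|Lx\|_\infty\le1$. Hence $v_{t-1}\ge Kv_t-1$ for all $t$, and
$$v_0\ge K^\ell\Big(\delta-\frac1{K-1}\Big)\ge\frac{\delta K^\ell}2 .$$
By (9), $\|x/v_0-\phi\|_\infty\le2G/(\delta K^\ell)\le K^{-q}/4$. So $x$ is decodable, and it yields $X_1Y_1$. ∎

### 4.3 Part (b)

Let $e$ and $b$ be the basis vectors of the coordinates $v_\ell$ and $v_0$ respectively, and put
$$A=L^TL+ee^T .$$
This matrix is positive definite because $e^T\phi\ne0$. Its entries have $O((c+1)\log n)$ bits.

We first show that (10) makes $x$ decodable. Let $y=Ax$. Its $v_0$-coordinate lies in $[\delta,2]$, and its other coordinates lie in $[-1,1]$. Since $L\phi=0$,
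$$K^{-\ell}v_\ell=\phi^TAx=\phi^Ty\ge\delta-NG/K\ge\delta/2 .$$
Put $\sigma=(2N\|x\|_\infty)^{1/2}$. Then
$$\|Lx\|_2^2+v_\ell^2=x^Ty\le\sigma^2 .$$
So $\sigma\ge v_\ell\ge\delta K^\ell/2\ge4NG$, and (9) gives $\|x-v_0\phi\|_\infty\le G\sigma$. It follows that
$$|v_0|\ge\|x\|_\infty-G\sigma=\frac{\sigma^2}{2N}-G\sigma\ge\frac{\sigma^2}{4N},$$
and therefore
$$\|x/v_0-\phi\|_\infty\le\frac{4NG}\sigma\le\frac{8NG}{\delta K^\ell}\le\frac{K^{-q}}4 .$$

Writing down $A$ itself requires matrix products, namely the $2k$ Gram matrices $X_i^TX_i$ and $Y_j^TY_j$. Given these, it takes time $\tilde O(n^2)$. So $2k$ instances of MM and one solver call produce all $k^2$ products $X_iY_j$.

This gain gives a recursion. To multiply two $kn\times kn$ zero–one matrices, split them into $n\times n$ blocks $X_{it}$ and $Y_{tj}$. For each $t\le k$, apply the gadget to $X_{1t},\dots,X_{kt},Y_{t1},\dots,Y_{tk}$, computing the Gram matrices recursively. Then sum over $t$.

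Let $n_0$ be the size of the original instance, padded to a power of $k$. Check each decoded product with $O(\log n_0)$ rounds of Freivalds' test [Fre77], and repeat a failed solver call up to $O(\log n_0)$ times. There are polynomially many calls, so the total error probability can be made at most $1/3$. The running time satisfies
$$T(kn)\le2k^2\,T(n)+n^a\operatorname{polylog}(n_0).$$
Since $a>2$, we can choose the constant $k$ so that $2k^2<k^a$. Then $T(n_0)=\tilde O(n_0^a)$. ∎

## 5. Proof of Theorem 3

The next lemma is the classical device of packing many entries into one long number; see for example [Pan84]. Matrix norms in this section are spectral norms.

**Lemma 9.** Let $0<\eta<1$. Two real matrices with dimensions $O(n)$ and entries in $[-2,2]$ can be multiplied, with error of norm at most $\eta$, using $O(n^2\log(n/\eta))$ arithmetic operations and comparisons.

*Proof.* By binary search, round all entries to multiples of $2^{-r}$, where $r=\Theta(\log(n/\eta))$ is large enough for the error bound. After scaling, it remains to multiply integer matrices $X,Y$ with $O(r)$-bit entries exactly.

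Let $K=2^{O(r)}$ be a power of two such that all entries of $XY$ have absolute value below $K/2$. Compute $X(Yv)$ for $v=(1,K,K^2,\dots)^T$, using $O(n^2)$ operations. Add $(K/2)\sum_jv_j$ to each coordinate. Its base-$K$ digits are now the entries of one row of $XY$, each shifted by $K/2$.

Each coordinate has $O(nr)$ bits. Extract them from the top down by comparing with, and subtracting, precomputed powers of two. This takes $O(n^2r)$ operations in total. ∎

*Proof of Theorem 3.* We may assume $A\ne0$. Divide $A$ and $b$ by $n'\max_{ij}|A_{ij}|$, so that $1/n'\le\|A\|\le1$. Put $Q=I-A^TA$, so that $0\preceq Q\preceq I$.

Let $t$ be least with $2^t\ge4n(n'\kappa)^2/\varepsilon$. If $A$ has condition number at most $\kappa$, then
$$\|Q^{2^t}\|\le\big(1-(n'\kappa)^{-2}\big)^{2^t}\le\frac\varepsilon{4n}. \tag{11}$$

Use Lemma 9 with $\eta=24^{-t}\varepsilon/(4n)$ to compute $Q_0\approx Q$ and then $Q_{i+1}\approx Q_i^2$ for $i<t$. The errors $e_i=\|Q_i-Q^{2^i}\|$ satisfy $e_0\le\eta$ and $e_{i+1}\le e_i(2+e_i)+\eta$. By induction, $e_i\le4^i\eta\le1$. In particular $\|Q_i\|\le2$, so the lemma applies at each step. The total cost is $O(n^2\log^2(n\kappa/\varepsilon))$.

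(a) Compute $x=\prod_{i<t}(I+Q_i)\,A^Tb$ by matrix–vector products. Let $\bar x$ be the same expression with $Q^{2^i}$ in place of $Q_i$. Replacing one factor at a time gives
$$\|x-\bar x\|_2\le t\,3^t4^t\eta\,\|b\|_2\le\frac{\varepsilon}{4n}\|b\|_2 .$$
Write $b=Ax^*$. Then $A^Tb=(I-Q)x^*$, so the product telescopes to $\bar x=(I-Q^{2^t})x^*$. Since $Q$ commutes with $A^TA$, (11) gives
$$\|A\bar x-b\|_2=\|AQ^{2^t}x^*\|_2\le\frac\varepsilon{4n}\|b\|_2 .$$
Hence $\|Ax-b\|_2\le\varepsilon\|b\|_2$.

(b) Take $\varepsilon=1/2$. If the condition number is at most $\kappa$, then $\operatorname{tr}Q^{2^t}\le1/8$ by (11). If the rank is less than $n$, then $Q$ has eigenvalue $1$, so $\operatorname{tr}Q^{2^t}\ge1$. The computed trace $\operatorname{tr}Q_t$ has error at most $n4^t\eta\le1/8$. Comparing it with $1/2$ distinguishes the two cases. ∎
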